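\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Proof}{\noindent{\it Proof.} }
\newcommand{\QED}{\hfill{\bf Q.E.D.}\medskip}

\title{\Large\bf Hodge theory of compact locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lee form $\theta$ of a compact locally conformally K\"ahler (LCK) manifold
defines the twisted differentials $d-t\theta$, $t\in\C$. We prove that, for $t$
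outside a discrete set, their cohomology satisfies the $dd^c$-lemma, the Hodge
decomposition, the hard Lefschetz theorem and the Hodge--Riemann relations. This
settles the generic $dd^c$-problem of Ornea, Verbitsky and Vuletescu for all
compact LCK manifolds and in all bidegrees. Using the Gauduchon metric we obtain
a generic vanishing theorem. It follows that the Todd genus is zero whenever
$\theta$ is not exact. We show that this is the only universal linear relation
among the Chern numbers of such manifolds.
\\[4mm]
{\bf Running title:} Hodge theory of LCK manifolds
\end{abstract}

\section{Introduction and statement of the results}

A Hermitian manifold $(M,J,g)$ of complex dimension $n\ge2$ is called locally
conformally K\"ahler (briefly LCK) if its fundamental form satisfies
$d\omega=\theta\wedge\omega$ for a closed 1-form $\theta$, the Lee form. If
$\theta=d\varphi$ on an open set, then $e^{-\varphi}g$ is a K\"ahler metric
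there. The structure is said to be strict if $\theta$ is not exact. Throughout
the paper $M$ is compact and connected.

For a complex number $t$, called the weight, we put
$$
d_t=d-t\theta\wedge,\qquad \p_t=\p-t\theta^{1,0}\wedge,\qquad
\db_t=\db-t\theta^{0,1}\wedge .
$$
The cohomology $H^k_t$ of $d_t$ is the Morse--Novikov cohomology. The operator
$\db_t$ makes the trivial smooth line bundle into a holomorphic line bundle
$L_t$, and its cohomology groups are $H^q(M,\Omega^p\otimes L_t)$. The LCK
condition reads $d_1\omega=0$.

By a theorem of Vaisman \cite{Va1}, a strict LCK manifold carries no K\"ahler
metric, and his proof shows that the ordinary $dd^c$-lemma fails on it. Ornea
and Verbitsky \cite{OV1} conjectured that the lemma holds in weight one, i.e.\
that every $d_1$-exact $(1,1)$-form is $\p_1\db_1$-exact. Goto \cite{Go} found a
counterexample. Ornea, Verbitsky and Vuletescu \cite{OVV} then proposed a
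generic form of the problem:
\begin{quote}
{\it Does the $dd^c$-lemma for $d_t$ hold on a compact LCK manifold for all
weights $t$ outside a discrete set?}
\end{quote}
They gave a positive answer for Vaisman manifolds and for LCK manifolds with
potential. On these manifolds the twisted Dolbeault groups of generic weight are
all zero. This is no longer so after a single blow-up, when
$H^1(M,\Omega^1\otimes L_t)\ne0$ for every $t$. Twisted cohomology has also been
studied on other special classes, among them surfaces \cite{AD},
Oeljeklaus--Toma manifolds \cite{IO} and Kato manifolds \cite{IOP}; see
\cite{OV2} for a survey. For arbitrary strict LCK manifolds it was shown very
recently that the weight bundle has non-zero degree for every Gauduchon metric,
which excludes balanced metrics \cite{PSY,GO}. As far as we know, the problem
above has remained open, and no Hodge decomposition has been available on a
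general LCK manifold.

The purpose of this article is to solve the problem without any assumption on
the manifold or on its Lee class. We prove that there is a closed discrete set
$\Sigma\subset\C$ such that, for $t\notin\Sigma$, the $\p_t\db_t$-lemma holds in
every bidegree,
$$
H^k_t\cong\bigoplus_{p+q=k}H^q(M,\Omega^p\otimes L_t),
$$
and multiplication by $\omega^{n-k}$ is an isomorphism from $H^k_t$ to
$H^{2n-k}_{t+n-k}$ (see Theorem~\ref{main} below). The Hodge symmetry and the
Hodge--Riemann relations hold as well. Thus the Novikov numbers of a Lee class
obey the classical restrictions on the Betti numbers of a K\"ahler manifold.

In the strict case we show that the generic Hodge diamond has zero boundary.
More generally, $K_M\otimes V\otimes L_t$ has no cohomology if $V$ is Nakano
semipositive and $t$ is generic (Theorem~\ref{van}). In particular,
$$
\chi(M,\Oo_M)=0
$$
on every compact strict LCK manifold. In the last section we prove that the
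multiples of the Todd genus are the only linear combinations of Chern numbers
with this property (Theorem~\ref{chern}), and we give some examples.

Our use of conformal changes resembles Ivanov's treatment of quaternionic K\"ahler geometry with
torsion \cite[Section 2]{Iv}. There the geometry is attached to a conformal
class, and its torsion 1-form changes by an exact form under rescaling. Locally
conformally quaternionic K\"ahler structures are handled through their local
torsion-free metrics, while the global consequences of a closed non-exact
torsion form are read off in the Gauduchon metric \cite{Ga}. Here we work
with Laplacians. The local K\"ahler metrics give identities between them,
and the Gauduchon metric gives the vanishing theorems.

The difficulty is that these Laplacians lower the weight by one. On $k$-forms,
integration by parts shows that harmonic forms are closed when
$2\re t=k+1-n$, whereas the $L^2$-product separates them from exact forms when
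$2\re t=k-n$. Hodge theory needs both facts, and the two lines do not meet. We
carry each fact from its own line to generic weights by analytic continuation.

Twisted K\"ahler identities go back to Vaisman \cite{Va2}. Holomorphic families
of weighted operators are a standard tool on cones and on periodic ends
\cite{Ch,Ta}. The use of Hodge symmetry for generic vanishing is due to Green
and Lazarsfeld \cite{GL}, and our treatment of semipositive bundles adapts an
argument of Enoki \cite{En}.

\section{The weighted Laplacians}

Let $(M,\omega,\theta)$ be an LCK manifold. Under the change
$\omega\mapsto e^u\omega$ the Lee form becomes $\theta+du$, and multiplication
by $e^{tu}$ identifies the old and the new twisted complexes. Hence all the
cohomology groups above depend only on the conformal class.

Let $V$ be a Hermitian holomorphic vector bundle. We denote by $A^k$ the space
of smooth $V$-valued $k$-forms and by $d=\p+\db$ the exterior derivative of the
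Chern connection. For the trivial line bundle we speak of scalar forms. The
letter $D$ stands for any of $d,\p,\db$. The $L^2$-product $(\ ,\ )$ and the
formal adjoints $(\ )^*$ are taken with respect to $g$.

Locally we write $\theta=d\varphi$. A tilde marks the objects belonging to the
K\"ahler form $\tilde\omega=e^{-\varphi}\omega$. We have
\begin{equation}\label{loc0}
D(e^{-t\varphi}a)=e^{-t\varphi}D_ta .
\end{equation}

\noindent{\bf Definition.} On $k$-forms we set
\begin{equation}\label{def}
t^*=k-n-\bar t,\qquad D^\dagger_t=(D_{t^*})^*:A^k\to A^{k-1}.
\end{equation}
The {\it weighted Laplacian} of $D$ is
$\Box^D_t=D_{t-1}D^\dagger_t+D^\dagger_tD_t$.
\medskip

The reflection $t\mapsto t^*$ depends on the degree. Written out on $A^k$, the
Laplacian is
\begin{equation}\label{box}
\Box^D_t=D_{t-1}\,(D_{k-n-\bar t})^*+(D_{k+1-n-\bar t})^*\,D_t .
\end{equation}
Since taking adjoints is antilinear, $D_t^\dagger$ and $\Box^D_t$ are
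polynomials in $t$. Their principal symbols do not depend on $t$, and
$\Box^D_t$ is elliptic.

\begin{pro}\label{ident}
The adjoint of $D$ and its Laplacian with respect to $\tilde\omega$ satisfy
\begin{equation}\label{loc}
\tilde D^*(e^{-t\varphi}a)=e^{-(t-1)\varphi}D^\dagger_ta,\qquad
\tilde\Delta_D(e^{-t\varphi}a)=e^{-(t-1)\varphi}\Box^D_ta .
\end{equation}
If $D^2=0$, then
\begin{equation}\label{comm}
\Box^D_tD_t=D_{t-1}\Box^D_t .
\end{equation}
If $\Theta$ is the curvature of $V$ and $\Lambda$ is the contraction with
$\omega$, then
\begin{equation}\label{bkn}
\Box^{\db}_t=\Box^{\p}_t+[i\Theta,\Lambda].
\end{equation}
On scalar forms we have
\begin{equation}\label{kah}
\Box^d_t=2\Box^\p_t=2\Box^{\db}_t,\qquad
\db^\dagger_t\p_t=-\p_{t-1}\db^\dagger_t,\qquad
\Box^d_{t+1}(\omega\wedge a)=\omega\wedge\Box^d_ta .
\end{equation}
\end{pro}

\Proof On $k$-forms the integrand of the $L^2$-product of $\tilde\omega$ is
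$e^{(k-n)\varphi}$ times that of $\omega$. Therefore
$$
\tilde D^*b=e^{-(k-1-n)\varphi}D^*\bigl(e^{(k-n)\varphi}b\bigr).
$$
By (\ref{loc0}), $(D_s)^*=e^{-\bar s\varphi}D^*e^{\bar s\varphi}$. Taking
$b=e^{-t\varphi}a$ and $\bar s=k-n-t$, we get the first formula in (\ref{loc}).
The second follows from it and (\ref{loc0}).

The remaining formulas are obtained by applying to $e^{-t\varphi}a$ the
identity $\tilde\Delta_DD=D\tilde\Delta_D$, the Bochner--Kodaira--Nakano
identity and the K\"ahler identities of $\tilde\omega$
\cite[Chapters VI, VII]{De}. Here we use $\tilde\Lambda=e^{\varphi}\Lambda$ and
$\tilde\omega\wedge e^{-t\varphi}a=e^{-(t+1)\varphi}\omega\wedge a$. \QED

We introduce the spaces
$$
\Hh^k_t=\ker\Box^D_t\cap A^k,\qquad
Z^k_t=\ker D_t\cap\ker D^\dagger_t\cap A^k\subset\Hh^k_t .
$$
The elements of $\Hh^k_t$ will be called harmonic forms of weight $t$.

\begin{pro}\label{line}
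On $k$-forms we have
\begin{equation}\label{adj}
(\Box^D_{t+1})^*=\Box^D_{t^*},\qquad D^\dagger_{t^*}=(D_t)^* .
\end{equation}
If $2\re t=k+1-n$, then
\begin{equation}\label{pos}
(\Box^D_ta,a)=\|D_ta\|^2+\|D_t^\dagger a\|^2,\qquad a\in A^k,
\end{equation}
and consequently $\Hh^k_t=Z^k_t$.
\end{pro}

\Proof By (\ref{box}),
$$
\Box^D_{t+1}=D_t(D_{t^*-1})^*+(D_{t^*})^*D_{t+1},\qquad
\Box^D_{t^*}=D_{t^*-1}(D_t)^*+(D_{t+1})^*D_{t^*} .
$$
These operators are adjoint to each other. The second equality in (\ref{adj})
holds because $t^{**}=t$. If $2\re t=k+1-n$, then (\ref{box}) becomes
$D_{t-1}(D_{t-1})^*+(D_t)^*D_t$, and $D^\dagger_ta=(D_{t-1})^*a$. This gives
(\ref{pos}). \QED

\section{Harmonic forms of generic weight}

We say that a property holds for {\it generic} $t$ if it holds outside a closed
discrete subset of $\C$. The following lemma is a standard piece of analytic
Fredholm theory. We include the proof because we need its last assertion at the
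exceptional points too.

\begin{lem}\label{fred}
Let $P_t$ be a family of differential operators on $M$, polynomial in $t$, with
injective principal symbol independent of $t$. Put $h=\min_t\dim\ker P_t$. Then
$\dim\ker P_t=h$ for generic $t$. Moreover, on a disc about any $t_0\in\C$ there
are holomorphic $L^2$-valued functions $a_1(t),\dots,a_h(t)$ which form a basis
of $\ker P_t$ for $t\neq t_0$.
\end{lem}

\Proof Let $r$ be the order of $P_t$ and regard it as a map $W^{r,2}\to L^2$. By
the elliptic estimate, $P_{t_0}$ has finite-dimensional kernel $K$ and closed
range $R$. Let $\pi$ be the orthogonal projection onto $R$. For $t$ near $t_0$
the map $\pi P_t:K^\perp\to R$ is invertible. Hence $\ker\pi P_t$ is the graph
of a linear map $B_t:K\to K^\perp$, holomorphic in $t$. So $a\mapsto a+B_ta$
identifies $\ker P_t$ with the kernel of
$$
F_t:K\to R^\perp,\qquad F_ta=P_t(a+B_ta).
$$
Choose a minor of $F_t$ of maximal size which is not identically zero. On a
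smaller disc it vanishes at most at $t_0$. Cramer's rule, with denominators
cleared, gives holomorphic vectors on this disc which form a basis of $\ker F_t$
for $t\ne t_0$. Their number is at most $\dim K$. It is a locally constant
function of $t_0$, so it equals $h$ everywhere. \QED

\begin{pro}\label{gen}
Fix $D$ and $k$. For generic $t$ the following conditions hold:

i) $\Hh^k_t=Z^k_t$ and $\Hh^k_{t^*}=Z^k_{t^*}$;

ii) the $L^2$-product is a perfect pairing between $\Hh^k_t$ and $\Hh^k_{t^*}$.
\end{pro}

\Proof Apply Lemma~\ref{fred} to $\Box^D_t$ and to $(D_t,D^\dagger_t)$. By
Proposition~\ref{line} the two kernels agree along a real line, so their generic
dimensions are equal. Since one kernel contains the other, they agree for
generic $t$. As $t\mapsto t^*$ is a homeomorphism of $\C$, this proves i).

Let $h$ be the generic dimension of $\Hh^k_t$. We may assume $h>0$. Given $t_0$,
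take families $a_i(t)$ near $t_0$ and $b_j(s)$ near $t_0^*$ as in
Lemma~\ref{fred}. The function
$$
\delta(t)=\det\bigl((a_i(t),b_j(t^*))\bigr)
$$
is holomorphic near $t_0$, because $t^*$ is antiholomorphic in $t$ and the
product is antilinear in its second argument. Thus, on a small punctured disc
about $t_0$, condition ii) holds either everywhere or nowhere. The points $t_0$
of each of these two kinds form an open set, so only one kind occurs. On the
line $2\re t=k-n$ we have $t^*=t$, and the pairing is positive definite. Hence
every point is of the first kind, which proves ii). \QED

We now obtain a Hodge theorem for the weighted Laplacians. Put
$$
C^k_t=\{a\in A^k:\ (a,b)=0\ \mbox{ for all }\ b\in\Hh^k_{t^*}\}.
$$
We omit the upper index when summing over all degrees.

\begin{thm}\label{hodge}
Suppose that $D^2=0$. Let $S$ be a closed discrete set outside which the
conclusions of Proposition~\ref{gen} hold in all degrees. If $t\notin S$, then
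\begin{equation}\label{dec}
A^k=\Hh^k_t\oplus C^k_t,\qquad D_tA^{k-1}\subset C^k_t .
\end{equation}
If also $t+1\notin S$, then:

i) $\Box^D_{t+1}:C_{t+1}\to C_t$ is bijective, and its inverse takes
$D_t$-closed forms to $D_{t+1}$-closed forms;

ii) every cohomology class of $D_t$ contains exactly one form of $\Hh_t$.
\end{thm}

\Proof The splitting in (\ref{dec}) restates Proposition~\ref{gen} ii). If
$b\in\Hh^k_{t^*}$, then $(D_t)^*b=D^\dagger_{t^*}b=0$ by (\ref{adj}) and
Proposition~\ref{gen} i). So $b$ is orthogonal to the image of $D_t$, which
gives the inclusion in (\ref{dec}).

The image of the elliptic operator $\Box^D_{t+1}$ is the orthogonal complement
of the kernel of its adjoint. By (\ref{adj}) this image is $C_t$. The kernel
$\Hh_{t+1}$ is complementary to $C_{t+1}$, so the map in i) is bijective. Let
$a=\Box^D_{t+1}b$ be $D_t$-closed. Then $D_{t+1}b$ is harmonic by (\ref{comm}),
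and it lies in $C_{t+1}$ by (\ref{dec}). Hence it is zero, and i) is proved.

In the same situation we get $a=D_tD^\dagger_{t+1}b$. Thus the closed forms in
$C_t$ are exactly the exact forms. The forms in $\Hh_t$ are closed by
Proposition~\ref{gen} i), and ii) follows from (\ref{dec}). \QED

For $D=\db$ the Laplacian preserves the bidegree. Therefore
\begin{equation}\label{dolb}
H^q(M,\Omega^p\otimes V\otimes L_t)\cong\Hh^{p,q}_t
\end{equation}
for generic $t$. We denote the generic dimension of these spaces by
$h^{p,q}_\theta(V)$. By Lemma~\ref{fred},
\begin{equation}\label{min}
h^{p,q}_\theta(V)\le\dim\Hh^{p,q}_t\qquad\mbox{for every }t\in\C .
\end{equation}
For scalar forms we write $h^{p,q}_\theta$ and call these the {\it generic
Hodge numbers}.

\section{The Hodge decomposition and the generic $dd^c$-lemma}

In this section all forms are scalar. Let $H^{p,q}_t\subset H^{p+q}_t$ be the
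space of classes which contain a $d_t$-closed form of type $(p,q)$. Our main
result is the following

\begin{thm}\label{main}
Let $(M,\omega,\theta)$ be a compact LCK manifold of complex dimension $n$.
There is a closed discrete set $\Sigma\subset\C$ such that for $t\notin\Sigma$
the following statements hold.

i) A form which is $\p_t$-closed and $\db_t$-closed and belongs to
$\im\p_t+\im\db_t$ belongs to $\im\p_t\db_t$. In particular, every $d_t$-exact
form of pure type is $\p_t\db_t$-exact.

ii) $H^k_t=\bigoplus_{p+q=k}H^{p,q}_t$, where
$H^{p,q}_t\cong H^q(M,\Omega^p\otimes L_t)$ and
$\overline{H^{p,q}_t}=H^{q,p}_{\bar t}$.

iii) For $k\le n$ the map $\omega^{n-k}\wedge:H^k_t\to H^{2n-k}_{t+n-k}$ is an
isomorphism.

iv) Let $k=p+q\le n$ and $2\re t=k-n$. If a $d_t$-closed $(p,q)$-form $a$
represents a non-zero class annihilated by $\omega^{n-k+1}$, then
$$
i^{p-q}(-1)^{k(k-1)/2}\int_M\omega^{n-k}\wedge a\wedge\bar a>0 .
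$$
\end{thm}

\Proof By (\ref{kah}) the spaces $\Hh_t$, and hence the spaces $C_t$, are the
same for $D=d,\p,\db$, and they are sums of their components of pure type. We
write $\Box_t=\Box_t^\p=\Box_t^{\db}$. Let $S$ be the union of the sets of
Theorem~\ref{hodge} for the three operators, and put
$$
\Sigma=\bigcup_{j=0}^{n+1}(S-j).
$$

Let $a$ be as in i). By (\ref{dec}) it lies in $C_t$. Using Theorem~\ref{hodge}
i) twice, we write
$$
a=\Box_{t+1}b,\qquad b=\Box_{t+2}c,\qquad b\in C_{t+1},\quad c\in C_{t+2}.
$$
The forms $b$ and $c$ are unique. The same theorem, applied to $\p$ and to
$\db$, shows that they are closed under both operators in their respective
weights. Hence $a=\db_t\db^\dagger_{t+1}b$ and $b=\p_{t+1}\p^\dagger_{t+2}c$.
The second identity in (\ref{kah}) yields
$$
a=-\db_t\p_t\,\db^\dagger_{t+1}\p^\dagger_{t+2}c
 =\p_t\db_t\bigl(\db^\dagger_{t+1}\p^\dagger_{t+2}c\bigr).
$$
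This proves i).

By Theorem~\ref{hodge} ii), the projection onto $\Hh_t$ along $C_t$ identifies
$H^k_t$ with $\Hh^k_t$ and $H^q(M,\Omega^p\otimes L_t)$ with $\Hh^{p,q}_t$. This
projection preserves types, so it identifies $H^{p,q}_t$ with $\Hh_t^{p,q}$.
Complex conjugation exchanges $d_t$ and $d_{\bar t}$. This proves ii).

Multiplication by $\omega^{n-k}$ is a bijection $A^k\to A^{2n-k}$. By the last
identity in (\ref{kah}) it maps $\Hh^k_t$ onto $\Hh^{2n-k}_{t+n-k}$, and iii)
follows.

In iv) the weights $n-k$, $t$ and $\bar t$ of the three factors add up to zero.
By Stokes' theorem the integral depends only on the class of $a$, so we may take
$a$ harmonic. Then $\omega^{n-k+1}\wedge a$ is harmonic and exact, of weight
$t+n-k+1\notin S$. It vanishes by (\ref{dec}). Thus $a$ is pointwise primitive,
and the inequality follows from the pointwise Hodge--Riemann relations. \QED

The generic dimension $b_k(\theta)$ of $H^k_t$ is the $k$-th Novikov number. It
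depends only on the homotopy type of $M$ and on the class of $\theta$. Parts
ii) and iii) of Theorem~\ref{main} give at once

\begin{co}\label{nov}
On a compact LCK manifold
$$
b_k(\theta)=\sum_{p+q=k}h^{p,q}_\theta,\qquad
h^{p,q}_\theta=h^{q,p}_\theta=h_\theta^{n-q,n-p}.
$$
The number $b_k(\theta)$ is even for odd $k$, and
$b_k(\theta)\le b_{k+2}(\theta)$ for $k\le n-2$.
\end{co}

\noindent{\bf Remark 1.} The exceptional set cannot be avoided. Statement i)
fails for $t=0$ on every strict LCK manifold \cite{Va1}, and for $t=1$ on
Goto's examples \cite{Go}. It also fails for all half-integers $t\ge1$ on the
Hopf manifold $(\C^n\setminus0)/(z\sim2z)$ with $\varphi=-\log|z|^2$. Indeed,
$|z|^{-2t}z_1^{2t-2}dz_1\wedge dz_2$ is a non-zero $d_t$-exact form of type
$(2,0)$.

\section{The Gauduchon metric and vanishing theorems}

So far $\theta$ was allowed to be exact. From now on the LCK structure is
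strict. By Gauduchon's theorem \cite{Ga} we may choose $\omega$ in its conformal
class so that $\p\db\omega^{n-1}=0$. We need the following form of the usual
degree argument.

\begin{lem}\label{deg}
For every holomorphic vector bundle $W$ on $M$ we have $H^0(M,W\otimes L_t)=0$
for generic $t$.
\end{lem}

\Proof Since $\p\omega^{n-1}=(n-1)\theta^{1,0}\wedge\omega^{n-1}$ and
$\theta\neq0$, Stokes' theorem gives
$$
\kappa:=-\int_Mi\p\theta^{0,1}\wedge\omega^{n-1}
=(n-1)\int_Mi\theta^{1,0}\wedge\theta^{0,1}\wedge\omega^{n-1}>0 .
$$
Fix a Hermitian metric on $W$. There is a constant $c$, determined by its
curvature, such that $i\p\db\log|\sigma|^2\ge-c\,\omega$ in the sense of
currents for every non-zero local holomorphic section $\sigma$. Suppose that
$\db_ts=0$ and $s\ne0$. Taking $\sigma=e^{-t\varphi}s$, we obtain on $M$
$$
i\p\db\log|s|^2-2(\re t)\,i\p\theta^{0,1}\ge-c\,\omega .
$$
We multiply by $\omega^{n-1}$ and integrate. The first term drops out by the
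Gauduchon condition, and $2\kappa\re t\ge-c\int_M\omega^n$. So there are no
non-zero sections when $\re t$ is sufficiently negative. It remains to apply
Lemma~\ref{fred} to $\db_t$ acting on sections of $W$. \QED

\begin{thm}\label{van}
Let $M$ be a compact strict LCK manifold and let $V$ be a Nakano semipositive
holomorphic vector bundle. Then, for generic $t$,
$$
H^q(M,K_M\otimes V\otimes L_t)=0,\qquad q=0,\dots,n .
$$
In particular, $\chi(M,K_M\otimes V)=0$.
\end{thm}

\Proof Fix $q$. By Lemma~\ref{deg} we can choose $t$ with $2\re t=q+1$ and
\begin{equation}\label{zero}
H^0(M,\Omega^{n-q}\otimes V\otimes L_{t-q})=0 .
\end{equation}
Let $a$ be a $V$-valued $(n,q)$-form with $\Box^{\db}_ta=0$. Its degree is
$k=n+q$, so (\ref{pos}) applies. Together with (\ref{bkn}) it gives
$$
0=\|\p^\dagger_ta\|^2+([i\Theta,\Lambda]a,a).
$$
On forms of type $(n,q)$ the last term is non-negative by Nakano semipositivity.
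Hence $\p^\dagger_ta=0$, that is, $\tilde\p^*(e^{-t\varphi}a)=0$ by (\ref{loc}).

Write $a=\omega^q\wedge b$ with $b$ of type $(n-q,0)$. Then
$e^{-t\varphi}a=\tilde\omega^q\wedge e^{-(t-q)\varphi}b$, and the complex linear
Hodge operator $\tilde*$ takes this form to a non-zero constant multiple of
$e^{-(t-q)\varphi}b$. Since $\tilde\p^*=-\tilde*\,\db\,\tilde*$, we get
$\db_{t-q}b=0$. Now (\ref{zero}) forces $b=0$.

Thus $\Hh^{n,q}_t=0$ for this value of $t$, and $h^{n,q}_\theta(V)=0$ by
(\ref{min}). The first claim follows from (\ref{dolb}). The second holds because
the index of the complex $\db_t$ does not depend on $t$. \QED

Taking $V$ trivial and using Corollary~\ref{nov} and Serre duality, we obtain

\begin{co}\label{todd}
On a compact strict LCK manifold $h^{p,q}_\theta=0$ whenever $p$ or $q$ is equal
to $0$ or $n$. The Todd genus $\chi(M,\Oo_M)$ is zero.
\end{co}

For example, $c_1c_2=0$ on every strict LCK threefold. The Todd genus is
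invariant under deformations and under bimeromorphic maps. So no sequence of
these operations leads from a compact complex manifold with $\chi(\Oo)\ne0$ to a
strict LCK manifold.

\section{Chern numbers of LCK manifolds}

In this section we show that Corollary~\ref{todd} is sharp. By a {\it
modification over a point} $x\in M$ we mean a composition $\pi:\hat M\to M$ of
blow-ups of coherent ideals whose zero sets lie over $x$, with $\hat M$ smooth.
The next lemma is proved by the known argument for blow-ups of LCK manifolds
\cite{OVV0}.

\begin{lem}\label{mod}
A modification over a point of a strict LCK manifold is strict LCK.
\end{lem}

\Proof After a conformal change we may assume that $\theta=0$ on a ball $U$
about $x$. There is a $\pi$-ample line bundle which is trivial outside
$\pi^{-1}(x)$. It has a Hermitian metric whose curvature form $\beta$ is
supported in $\pi^{-1}(U)$ and positive near $\pi^{-1}(x)$. For small
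$\varepsilon>0$ the form $\pi^*\omega+\varepsilon\beta$ is positive. It is LCK
with Lee form $\pi^*\theta$, because $\pi^*\theta\wedge\beta=0$. This Lee form is
not exact, since a loop in $M$ can be moved away from $x$. \QED

Let $2\le k\le n-1$, let $Y$ be a product of projective spaces of total
dimension $n-k$, and let $A=\Oo(1,\dots,1)$. We denote by $N_m$ the total space
of $(A^{-m})^{\oplus k}$ and identify $Y$ with its zero section.

\begin{lem}\label{emb}
Let $m\ge1$ and $x\in M$. There is a modification $\pi:\hat M\to M$ over $x$
which contains a neighbourhood of $Y$ in $N_m$ as an open subset, with
$\pi(Y)=x$.
\end{lem}

\Proof It is enough to treat the origin of $\C^n$. The manifold $N_m$ is a
quasi-projective toric variety. Its ring of regular functions is
$\bigoplus_lH^0(Y,A^{ml})\otimes S^l\C^k$. For large $l$ the $l$-th summand
contains a monomial divisible by all the homogeneous coordinates of $Y$ and all
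the fibre coordinates. Hence some primitive character $z_1$ of the torus
vanishes on every toric divisor. Complete it to a basis $z_1,\dots,z_n$ of the
character lattice. After multiplying $z_2,\dots,z_n$ by a high power of $z_1$,
all the $z_j$ vanish on every toric divisor. They define a birational morphism
$z:N_m\to\C^n$ with $z(Y)=0$.

Choose monomials $f_0,\dots,f_r$ in the $z_j$ which define a locally closed
embedding $N_m\to\CP^r$. Multiplying them by a common monomial, we may assume
that they are polynomials vanishing at the origin. On $N_m$ they generate an
invertible ideal whose zero set lies in the toric divisors. For large $e$ this
ideal contains $z_1^e,\dots,z_n^e$. The ideal
$$
I=(f_0,\dots,f_r,z_1^e,\dots,z_n^e)\subset\Oo_{\C^n}
$$
vanishes only at the origin and becomes invertible on $N_m$. So $z$ lifts to a
morphism $N_m\to\Bl_I\C^n\subset\C^n\times\CP^{r+n}$. Its composition with the
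linear projection to $\CP^r$ is the chosen embedding. Thus the lift is an
embedding, and it is open because both varieties are irreducible of dimension
$n$. By Hironaka's theorem we can resolve the singularities of $\Bl_I\C^n$ by
blow-ups which do not change its smooth part. \QED

The proof of the next theorem is modelled on the characterisation of the Todd
genus as the only birationally invariant combination of Chern numbers (see
\cite{KS}).

\begin{thm}\label{chern}
A rational linear combination of Chern numbers vanishes on all compact strict
LCK manifolds of complex dimension $n\ge2$ if and only if it is a multiple of
the Todd genus.
\end{thm}

\Proof The `if' part is Corollary~\ref{todd}. For the converse we use Milnor's
theorem \cite{St}: the rational complex cobordism ring is the polynomial ring on
any sequence of classes $x_k$ of complex dimension $k$ with $s_k(x_k)\ne0$. Here
$s_k$ is the integral of the sum of the $k$-th powers of the Chern roots. Put
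$$
x_1=[\CP^1],\qquad x_k=[\Bl_{pt}\CP^k]-[\CP^k],\quad k\ge2 .
$$
Let $H$ and $E$ be the hyperplane class and the exceptional class on
$\Bl_{pt}\CP^k$. Summing over the toric divisors, we find for $k\geq 2$
$$
s_k(x_k)=k(H-E)^k+H^k+E^k-(k+1)=-k+(-1)^{k-1}\ne0 .
$$
So the $x_k$ are polynomial generators, as are the $[\CP^k]$. The Todd genus is
$1$ on $x_1$ and $0$ on the other $x_k$. Its kernel in dimension $n$ is therefore
spanned by the classes $x_k[Y]$, where $2\le k\le n$ and $Y$ is a product of
projective spaces of total dimension $n-k$.

Let $\Phi$ be a combination of Chern numbers which vanishes on all strict LCK
$n$-folds. We have to show that $\Phi(x_k[Y])=0$. For $k=n$ this follows by
comparing a Hopf manifold with its blow-up at a point.

Let $k<n$. Let $P_m$ be the fibrewise projective completion of $N_m$, and put
$$
F(m)=\Phi(\Bl_YP_m)-\Phi(P_m),\qquad m\in\mathbb Z .
$$
Both manifolds are bundles over $Y$ associated with the circle bundle of
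$A^{-m}$, with fibres $\Bl_{pt}\CP^k$ and $\CP^k$. Integration over the fibres
shows that $F$ is a polynomial in $m$. Clearly $F(0)=\Phi(x_k[Y])$.

For $m\ge1$ let $\hat M$ be the modification of a Hopf manifold given by
Lemma~\ref{emb}. Both $\hat M$ and $\Bl_Y\hat M$ are strict LCK by
Lemma~\ref{mod}. By Chern--Weil theory, the change of a Chern number under a
blow-up depends only on a neighbourhood of the centre. Hence
$$
F(m)=\Phi(\Bl_Y\hat M)-\Phi(\hat M)=0,\qquad m\ge1 .
$$
It follows that $F(0)=0$, which completes the proof. \QED

\subsection{Examples}

Every generic Hodge number not covered by Corollary~\ref{todd} can be non-zero.
By Corollary~\ref{nov} it is enough to consider $p,q\ge1$ with $p+q\le n$. Blow
up a point of a Hopf manifold. In the exceptional divisor $\CP^{n-1}$ choose a
smooth complete intersection $Y$ of dimension $p+q-2$ with
$h^{p-1,q-1}(Y)\ne0$, and blow up $Y$. The resulting manifold $\hat M$ is strict
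LCK by Lemma~\ref{mod}. The bundles $L_t$ are trivial on $Y$. By the blow-up
formula for Dolbeault cohomology \cite{RYY}, $H^{q-1}(Y,\Omega_Y^{p-1})$ is a
direct summand of $H^q(\hat M,\Omega^p\otimes L_t)$ for all $t$. Thus
$h^{p,q}_\theta\ne0$.

Corollary~\ref{nov} gives obstructions which do not depend on the complex
structure. Let $X$ be the product of a primary Hopf surface blown up at a point
and the Calabi--Eckmann manifold $S^3\times S^3$. This is a compact complex
5-fold with fundamental group $\mathbb Z$. For every non-zero class in
$H^1(X,\mathbb R)$ the K\"unneth formula shows that the non-zero Novikov numbers
are $b_2=1$, $b_5=2$ and $b_8=1$. The inequality $b_2\le b_4$ fails, so there is
no strict LCK structure. There is no K\"ahler structure either, since the first
Betti number is one. Hence no compact complex manifold homotopy equivalent to
$X$ admits an LCK metric.

\end{document}
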